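\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\I{\mathbb I}
\def\cB{\mathcal B}\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cV{\mathcal V}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cY{\mathcal Y}
\def\bq{\mathfrak q}\def\n{\mathfrak n}\def\bP{\mathbf P}\def\bL{\mathbf L}
\def\ot{\otimes}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\id}{id}
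\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[The tensor product property]{The tensor product property for Nichols algebras of diagonal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a finite-dimensional complex pointed Hopf algebra whose group of group-likes is abelian. We prove the tensor product property for the cohomological supports of modules over the Drinfeld double $D(H)$, and we classify the thick tensor ideals in the stable categories of $D(H)$, $H$ and $H^*$. There is no restriction on the type of the Nichols algebra or on the roots of unity. The proof uses Hodge--Riemann relations for tensor products of simple modules, and harmonic metrics on representations of the Yoneda algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The base field is $\C$. Fix $\theta\in\N$ and put $\I=\{1,\dots,\theta\}$. Consider a finite abelian group $\Gamma$, elements $g_i\in\Gamma$ and characters $\chi_i\in\widehat\Gamma$, $i\in\I$. The matrix $\bq=(q_{ij})$, $q_{ij}=\chi_j(g_i)$, defines a braided vector space of diagonal type with basis $(x_i)_{i\in\I}$. We suppose that its Nichols algebra $\cB_\bq$ has finite dimension. Our general reference is \cite{AS}.

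Heckenberger \cite{H1} listed these matrices. Those of Cartan type give the positive parts of small quantum groups. The others are related to Lie superalgebras in characteristic zero or in positive characteristic, or remain unidentified. By \cite{A,AG}, every finite-dimensional pointed Hopf algebra with abelian group is a cocycle deformation of some bosonization $\cB_\bq\#\C\Gamma$.

\subsection{}
Andruskiewitsch, Angiono and Rossi Bertone \cite{AAR,AAR2} attached to $\bq$ a nilpotent Lie algebra $\n_\bq$, by means of an extension $Z_\bq\hookrightarrow\widetilde\cB_\bq\twoheadrightarrow\cB_\bq$ and its graded dual. For small quantum groups, extensions of this kind connect modules with geometry. They enter the computation of the cohomology \cite{GK} and the theory of hypersurface supports \cite{NP1}. The latter requires $\widetilde\cB_\bq$ to have finite global dimension, which fails as soon as one root is not a Cartan root. The Lie algebra $\n_\bq$ may even vanish, as in rows 6 and 7 of \cite[Table 1]{AAR}.

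The basic question about supports is whether they take tensor products to intersections and classify tensor ideals, as they do for finite groups \cite{BCR} and finite group schemes \cite{FP}. We answer it for every $\bq$.

\subsection{}
Let $H$ be a finite-dimensional pointed Hopf algebra with abelian group of group-likes, and let $R=H^\bullet(D(H),\C)$. This algebra is commutative and finitely generated; see \S\ref{ss:koszul} and \S\ref{ss:trace}. Modules are finite-dimensional unless stated otherwise. For a $D(H)$-module $M$, let $\supp M\subseteq\Spec R$ be the support of the $R$-module $\Ext^\bullet(M,M)$. A \emph{thick ideal} is a thick subcategory stable under tensoring on either side with arbitrary objects.

\begin{theorem}\label{th:main}
For all $D(H)$-modules $M$ and $M'$,
\[
\supp(M\ot M')=\supp M\cap\supp M'.
\]
Supports give a bijection between the thick ideals of the stable category of $D(H)$ and the specialization-closed subsets of $\Proj R$.
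\end{theorem}

Thus the Balmer spectrum \cite{Ba} of this category is $\Proj R$.

Now let $K$ be a finite-dimensional Hopf algebra whose category of Yetter--Drinfeld modules is tensor equivalent to that of $H$, for instance $H$ or $H^*$. Restriction from $D(K)$ gives a map $R\to H^\bullet(K,\C)$, with image $R_K$. We define the supports of $K$-modules over $R_K$.

\begin{theorem}\label{th:K}
Supports give a bijection between the thick ideals of the stable category of $K$ and the specialization-closed subsets of $\Proj R_K$. If $S$ is the sum of the simple $K$-modules, then
\[
\supp(M\ot S\ot M')=\supp M\cap\supp M'.
\]
If $K$ is quasitriangular, then $R_K=H^\bullet(K,\C)$ and $S$ may be omitted.
\end{theorem}

Without a braiding, the usual tensor product property can fail \cite{BW}. Nakano, Vashaw and Yakimov \cite{NVY} conjectured that the Balmer spectrum of a finite tensor category is $\Proj$ of the categorical centre $C$ of its cohomology. They constructed a continuous surjection onto $\Proj C$, under a finiteness hypothesis that holds here. Since $R_K\subseteq C$, Theorem \ref{th:K} proves their conjecture for these $K$.

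The closest earlier results concern Cartan type. Negron and Pevtsova treated quantum complete intersections and quantum Borel algebras of type $A$ \cite{NP1}. They also computed the Balmer spectrum of the small quantum group in type $A_1$, and over a dense open set in type $A$ \cite{NP2}. See \cite{Cou} for recent work on the naturality of these supports. Our theorems cover the super, modular and unidentified types as well, and their proof does not go through the list of \cite{H1}.

\subsection{}
Section \ref{sec:prelim} fixes notation and recalls the results that we use. In Section \ref{sec:hodge} we show that tensor products of simple modules satisfy the Hodge--Riemann relations. The starting point is a theorem of Kapranov and Schechtman \cite{KS}; the description of tensor products by nearby cycles is due, in Cartan type, to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}. In Section \ref{sec:harmonic} we transfer the harmonic theory of Corlette \cite{Co} and Simpson \cite{Si} from local systems to representations of the Yoneda algebra. This yields a K\"unneth formula at each point of $\Spec R$, from which the theorems are deduced in Section \ref{sec:proof}.

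\section{Preliminaries}\label{sec:prelim}

\subsection{The double and its graded modules}
Cocycle deformations do not change the braided category of Yetter--Drinfeld modules. So we may assume that $H=\cB\#\C\Gamma$, with $\cB=\cB_\bq$. We identify modules over $D=D(H)$ with Yetter--Drinfeld modules over $\cB$ in ${}^\Gamma_\Gamma\mathcal{YD}$.

Put $G=\Gamma\times\widehat\Gamma$. Then $D\simeq\cB\ot\C G\ot\cB^-$, where $\cB^-$ is generated by elements $y_i$ with $x_iy_j-y_jx_i=\delta_{ij}(g_i-\chi_i)$. We have the Hopf subalgebras $D^+=\cB\,\C G$ and $D^-=\cB^-\C G$. Grade $D$ by $\Z^\theta$, with $\deg x_i=\alpha_i=-\deg y_i$, and write $|\gamma|$ for the height of $\gamma\in\Z^\theta$. Let $\cO$ be the category of graded modules, with shifts $M\langle\gamma\rangle$. Unadorned $\Hom$ and $\Ext$ are taken over $D$.

For $\mu\in\widehat G$ set
\[
\Delta_\mu=D\ot_{D^-}\C_\mu,\qquad \nabla_\mu=\Hom_{D^+}(D,\C_\mu).
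\]
The head of $\Delta_\mu$ is the socle $L_\mu$ of $\nabla_\mu$, and has lowest degree $0$. The $L_\mu$ are the simple modules. Put
\[
\bL=\textstyle\bigoplus_\mu L_\mu,\qquad E=\Ext^\bullet(\bL,\bL).
\]
For $M,M'\in\cO$ there is the usual spectral sequence of highest weight theory,
\begin{equation}\label{eq:ss}
\textstyle\bigoplus_\mu\Ext^\bullet(\Delta_\mu,M')\ot\Ext^\bullet(M,\nabla_\mu)\Longrightarrow\Ext^\bullet(M,M').
\end{equation}
To construct it, start with $X_n=M'$ for $n\ll0$. Given a complex $X_n$ living in heights $\ge n$, map it to the complex coinduced from its part of height $n$, and let $X_{n+1}$ be the fibre. The coinduced complex is the sum of the $\Ext_\cO^\bullet(\Delta_\mu\langle\gamma\rangle,M')\ot\nabla_\mu\langle\gamma\rangle$ with $|\gamma|=n$. In a fixed cohomological degree only finitely many $n$ contribute, which gives convergence.

The map $X_n\to M'$ is universal among maps from complexes living in heights $\ge n$. Hence \eqref{eq:ss} respects any further compatible grading on the category. Also, if $a\in\Ext^\bullet(L_\mu,M')$ and $b\in\Ext^\bullet(M,L_\mu)$, then the tensor product of their images on the left of \eqref{eq:ss} is a permanent cycle representing $ab$.

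\subsection{A projective generator}\label{ss:P}
Replace $\Gamma$ by $\Gamma\times\Z$, giving $x_i$ degree $(g_i,1)$ and letting $\Z$ act trivially on $\cB$. For a root of unity $t$, let $\cO_t$ consist of the graded Yetter--Drinfeld modules on which $1\in\Z$ acts by $t$ and whose $\Z$-degree is the height. The commutation rule becomes $x_iy_i-y_ix_i=tg_i-\chi_i$. We have $\cO_1=\cO$ and $\cO_t\ot\cO_{t'}\subseteq\cO_{tt'}$.

The Verma modules $\Delta_{\mu,t}$ are simple for all but finitely many $t$. Indeed, their Shapovalov determinants are polynomials in $t$, and at $t=0$ they reduce to determinants of the nondegenerate pairing that defines $\cB$. Choose $t$ so that all $\Delta_{\mu,t^{\pm1}}$ are simple. They then coincide with the coinduced modules, so they are free over $\cB^-$. By the tensor identity,
\begin{equation}\label{eq:P}
\bP=\textstyle\bigoplus_\mu\Delta_{\mu,t}\ot\Delta_{0,t^{-1}}\in\cO
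\end{equation}
is a free $D$-module of rank one.

Let $\rho$ be the character of $\Z^\theta$ with $\rho(\alpha_i)=q_{ii}$. The Drinfeld element gives a natural automorphism of the objects of $\cO_t$, namely $\vartheta(v)=\rho(\deg v)\,\mathcal S(v_{(-1)})v_{(0)}$, where $\mathcal S$ is the antipode. It satisfies $\vartheta_{M\ot M'}\,c^2=\vartheta_M\ot\vartheta_{M'}$, where $c^2$ is the double braiding. So on a tensor product of two simple objects, $\vartheta$ and $c^{-2}$ have the same unipotent part. On $\cO$ this unipotent part $\vartheta_u$ commutes with shifts, and so is given by a central element of $D$.

\subsection{Supports}\label{ss:supp}
Let $K$ and $S$ be as in Theorem \ref{th:K}, or let $K=D$. Suppose that $R$ is finitely generated and that all $\Ext$ modules are finite over $R$. Supports are then defined on the bounded derived category, and the following facts are standard; see \cite{BCR,NVY}. We write $\langle M\rangle$ for the thick ideal generated by $M$.
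\begin{itemize}
\item $\supp M$ is the support of $\Ext^\bullet_K(S,M)$. It contains the support of every object of $\langle M\rangle$. It lies in the vertex of $\Spec R$ exactly when $M$ is perfect.
\item For homogeneous $\zeta_1,\dots,\zeta_r\in R$, let $\kappa(\zeta)$ be the tensor product of their cones, a complex of $D$-modules. Then $\supp(\kappa(\zeta)\ot M)=V(\zeta)\cap\supp M$. If the $\zeta_i$ annihilate $\Ext^\bullet_K(M,M)$, then $M$ is a summand of $\kappa(\zeta)\ot M$.
\end{itemize}
Thus every closed cone in $\supp\C$ is a support, and the classification of thick ideals reduces to the implication
\begin{equation}\label{eq:build}
\supp M\subseteq\supp M'\quad\Longrightarrow\quad M\in\langle M'\rangle .
\end{equation}

\subsection{Hodge modules}\label{ss:mhm}
We use Saito's theory \cite{S1,S2} with complex coefficients, that is, direct summands of complexified real mixed Hodge modules. Polarizations are written as Hermitian forms, as in \cite{SS}. Let $\cF^\vee$ be the complex conjugate of the Verdier dual of $\cF$. Sesquilinear forms are antilinear in the first variable.

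Duality, external products, stalks and nearby cycles are local in the classical topology, and so is the property of being a morphism. Pure modules decompose by strict support. The intersection complex of a Hermitian local system of finite order, on a variety of dimension $d$, is a polarized Hodge module. We twist it by a line of type $(-d,0)$, so that it has weight $0$. These normalized objects and their polarizations are compatible with external products and closed direct images.

Let $\psi$ be the perverse nearby cycle functor, with all eigenvalues included, twisted by a line of type $(1,0)$. It commutes with ${}^\vee$, with closed direct images, and with external products in the other variables. Let $N$ be $\pm(2\pi i)^{-1}$ times the logarithm of the unipotent part of the monodromy. For one fixed choice of the sign, the following holds \cite[\S5]{S1}.
\begin{enumerate}
\item[(H)] If $\cF$ is polarized of weight $0$, then $N$ is a self-adjoint endomorphism of $\psi\cF$ of type $(-1,-1)$. It induces isomorphisms $N^k:\gr^W_k\psi\cF\to\gr^W_{-k}\psi\cF$, and the form $(\,\cdot\,,N^k\,\cdot\,)$ polarizes the kernel of $N^{k+1}$ in $\gr_k^W\psi\cF$.
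\end{enumerate}
For a Hodge structure $U$, we denote by $Q$ the canonical pairing $U^\vee\times U\to\C$ multiplied by $(-1)^q$ on $(U^\vee)^{p,q}$. Polarizations are the forms that become positive definite after this change of sign.

Finally, Deligne's splitting \cite[1.2.11]{D1} identifies each mixed Hodge structure with its associated graded space, functorially and compatibly with tensor products. We call the negative of the weight the \emph{Hodge degree}.

\section{Hodge structures on Yetter--Drinfeld modules}\label{sec:hodge}

\subsection{Factorizable sheaves}
Let $J$ be a finite set of colours. For $\gamma\in\N_0^J$, put $\Sym^\gamma=\prod_j\Sym^{\gamma_j}\C$; its points are coloured divisors on $\C$. Let $\cV$ be an abelian braided category with biexact tensor product. A \emph{factorizable collection} consists of $\cV$-valued perverse sheaves $F_\gamma$ on $\Sym^\gamma$, constructible for the stratification by multiplicities, with $F_0$ the unit object, together with isomorphisms
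\[
F_{\gamma_1+\dots+\gamma_r}\simeq F_{\gamma_1}\boxtimes\dots\boxtimes F_{\gamma_r}
\quad\text{over }\textstyle\prod_k\Sym^{\gamma_k}U_k
\]
for disjoint discs $U_1,\dots,U_r$. These isomorphisms are associative, and they change by the braiding when the discs move.

Kapranov and Schechtman \cite[\S3.3 and Ch.~4]{KS} construct an equivalence from connected graded bialgebras $B$ in $\cV$ to factorizable collections, with the following properties.
\begin{enumerate}
\item[(K1)] The collection of $B$ is represented by explicit Cousin complexes. Their stalks are sums of tensor products of homogeneous components of $B$, and their maps are built from the product, the coproduct and the braiding. The stalk at the origin is the bar complex.
\item[(K2)] The Nichols algebra of an object $V$ goes to the intersection complexes of the local systems given by the sign-twisted braid group actions on $V^{\ot n}$.
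\end{enumerate}
They work with one colour, and the coloured version follows. Indeed, the Cousin complexes make sense with multiplicities in $\N_0^J$, and their direct images under the finite maps $\Sym^\gamma\to\Sym^{|\gamma|}$ are the components of the original ones. Direct image is an equivalence on $\N_0^J$-graded factorizable collections, by induction on $|\gamma|$. Off the small diagonal, both sides are determined by factorization. Over the small diagonal the map is an isomorphism, so the data needed to extend across it are the same.

We take for $\cV$ graded Yetter--Drinfeld modules over the group. We add to $\I$ a \emph{marked} colour, and discard all components of degree greater than one in it. A bialgebra with unmarked part $\cB$ is then $\cB\oplus(M\ot\cB)$, for a Yetter--Drinfeld module $M$ over $\cB$ \cite{BD}. So $M$ gives perverse sheaves $F_\gamma(M)$ on $\C\times\Sym^\gamma$. The functor $F$ is an equivalence onto the collections with one marked point that factorize against the collection of $\cB$.

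By (K1), $F$ is exact and
\begin{equation}\label{eq:stalk}
H^{-i-1}(F_\gamma(M))_0\simeq\Tor_i^\cB(\C,M)_\gamma .
\end{equation}
The Cousin complexes also show that shifting $M\in\cO$ by $\delta\in\N_0^\theta$ is direct image under the closed embedding that adds $\delta$ times the marked point to the divisor. This extends $F$ to modules with negative degrees.

If $L\in\cO_t$ is simple with lowest component $\C w$ in degree $0$, then $\cB\oplus(L\ot\cB)$ is the truncated Nichols algebra on the $x_i$ and $w$. By (K2), $F_\gamma(L)$ is the intersection complex of a rank one local system of finite order.

Given $M$ and $M'$, we glue external products by factorization to obtain sheaves $F(M)\odot F(M')$ with two distinct marked points $z\ne z'$. Let $\psi$ denote nearby cycles for the function $z-z'$.

\begin{proposition}\label{prop:fusion}
There is a natural isomorphism $\psi(F(M)\odot F(M'))\simeq F(M\ot M')$, compatible with factorization and, on $\cO$, with shifts. It takes the monodromy to $c^{\pm2}$, with a fixed sign.
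\end{proposition}

\begin{proof}
Use two marked colours. Among the bialgebras with prescribed parts $\cB$, $M$ and $M'$, the bosonization of the tensor algebra of $M\oplus M'$ is initial, and that of the cotensor algebra is terminal. Put $\cF=F(M)\odot F(M')$, and let $j$ be the inclusion of the locus $z\neq z'$. The initial and terminal collections extending $\cF$ are $j_!\cF$ and $j_*\cF$. So the equivalence takes the canonical map between the two bialgebras to $j_!\cF\to j_*\cF$.

On $(M\ot M')\oplus(M'\ot M)$ the canonical map is $\left(\begin{smallmatrix}1&c\\c&1\end{smallmatrix}\right)$, with kernel isomorphic to $\ker(1-c^2)$. By (K1),
\[
\ker(j_!\cF\to j_*\cF)\simeq F(\ker(1-c^2)).
\]
The left side is the subsheaf of monodromy invariants of $\psi\cF$ \cite{Be}.

Now adjoin another factor $\Z$ to the group, give $M'$ degree $1$ in it, and replace $M$ by $M\ot U$, for a finite-dimensional representation $U$ of this factor. This tensors $c^2$ with the generator $u$ of $\Z$, and tensors $\cF$ with the corresponding local system in $z-z'$. Take for $U$ the dual of $\C[u^{\pm1}]/(p)$. The two sides become the kernels of $p$ evaluated on the monodromy and on $c^{\pm 2}$. The isomorphism is natural in $U$, and the limit over $p$ proves the claim.
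\end{proof}

\subsection{Hodge objects}
The collection of $\cB$ consists of intersection complexes. We give them their polarized Hodge structures of weight $0$. The factorization isomorphisms respect these structures, because they do so on the open strata.

\begin{definition}
A \emph{Hodge object} is an $M\in\cO$ with a structure of mixed Hodge module on each $F_\gamma(M)$, preserving the weight decomposition in $\cV$, such that the factorization isomorphisms are isomorphisms of mixed Hodge modules.
\end{definition}

Hodge objects form an abelian category, stable under shifts and under tensoring with mixed Hodge structures. Each $L_\mu$ is a Hodge object of weight $0$.

The braidings of weight spaces are scalars of modulus one, so ${}^\vee$ preserves factorizable collections. It defines an exact duality $M\mapsto M^\vee$ on Hodge objects, which commutes with shifts. The polarizations identify $L_\mu^\vee$ with $L_\mu$.

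For simple $L$ and $L'$, the sheaves $F(L)\odot F(L')$ are again intersection complexes, polarized of weight $0$. By Proposition \ref{prop:fusion}, $L\ot L'$ is a self-dual Hodge object whenever it lies in $\cO$. In particular this applies to $\bP$.

\begin{lemma}\label{lem:hodge}
Let $M$ and $M'$ be Hodge objects.
\begin{enumerate}
\item[(a)] $\Hom_\cO(M,M')$ carries a mixed Hodge structure for which evaluation and composition are morphisms.
\item[(b)] $M$ has a weight filtration by Hodge subobjects. Its layers are sums of objects $U\ot L_\mu\langle\gamma\rangle$, with $U$ a pure Hodge structure.
\item[(c)] $M\ot M'$ is a Hodge object, functorially and compatibly with shifts and with tensoring by mixed Hodge structures. There is a natural isomorphism $(M\ot M')^\vee\simeq M^\vee\ot M'^\vee$ with the same compatibilities.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space $\Hom(F_\gamma(M),F_\gamma(M'))$ is the zeroth cohomology of the internal Hom complex, so it has a mixed Hodge structure with these properties. A family of maps commutes with factorization if and only if certain pairs of germs agree in the stalks of the internal Hom complexes. Both germs are given by morphisms of mixed Hodge structures. Hence $\Hom_\cO(M,M')$ is a limit of mixed Hodge structures. Being finite-dimensional, it is one itself.

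(b) The weight filtration is local, hence factorizable. So is the decomposition of a pure object by strict support. The support of $F(L_\mu\langle\gamma\rangle)$ determines $\gamma$, and in $\cO$ there are no extensions between simple modules with the same lowest degree. So pure objects are semisimple in $\cO$, and (a) gives the statement.

(c) It suffices to put on $F(M)\odot F(M')$ a structure of algebraic mixed Hodge module that agrees locally with the external product; such a structure is unique. For $M=M'=\bP$, use \eqref{eq:P}: start from the intersection complexes with four marked points, and take nearby cycles for the two pairs. By (a), every Hodge object is the cokernel of a morphism between sums of objects $U\ot\bP\langle\gamma\rangle$. The induced maps on $\odot$ are morphisms of mixed Hodge modules locally, hence globally, and their cokernel gives the structure. Now apply $\psi$. Both $\odot$ and $\psi$ commute with ${}^\vee$.
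\end{proof}

By (a) and Deligne's splitting, the algebra $\End(\bP)$ and its modules $\Hom(\bP,M)$ are graded by Hodge degree. Pass to the basic algebra $A$ by a graded Morita equivalence, normalized so that each $L_\mu$ lies in degree $0$. We obtain an exact functor $\omega$ from Hodge objects to graded $A$-modules. On forgetting the gradings, it is the Morita equivalence between $D$ and $A$. By (b),
\[
\omega(M)^k=\textstyle\bigoplus_\mu\Hom(L_\mu,\gr^W_{-k}M),
\]
and $\omega(M)^{\ge k}$ is a submodule with semisimple layers. Taking $M=\bP$, we see that $A=\bigoplus_{k\ge0}A^k$, with $A^0=\bigoplus_\mu\C e_\mu$.

Let $T=\omega(\bP\ot\bP)$, regarded through the Morita equivalence as a graded $(A,A\ot A)$-bimodule. The tensor product of $D$-modules becomes
\begin{equation}\label{eq:T}
X\ot X'=T\ot_{A\ot A}(X\boxtimes X').
\end{equation}
Thus it lifts to graded modules, compatibly with $\omega$. Since it is biexact, $T$ is projective over $A\ot A$.

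Let $N\in A$ be the central element $\pm(2\pi i)^{-1}\log\vartheta_u$. By \S\ref{ss:P} and Proposition \ref{prop:fusion}, we can choose the sign so that $N$ is the operator in (H) on every tensor product of two simple objects. Looking at $\bP$, we get $N\in A^2$.

The identifications $L_\mu^\vee=L_\mu$ and the pairing of \S\ref{ss:mhm} give natural perfect pairings $Q:\omega(M^\vee)\times\omega(M)\to\C$, between degrees $-k$ and $k$.

\begin{proposition}\label{prop:star}
There is a graded antilinear anti-automorphism $\star$ of $A$ such that $Q(av,w)=Q(v,a^\star w)$ for all Hodge objects. It satisfies
\[
e_\mu^\star=e_\mu,\qquad N^\star=-N,\qquad a^{\star\star}=(-1)^ka\quad(a\in A^k).
\]
\end{proposition}

\begin{proof}
Consider the natural linear endomorphisms $\eta$ of $\omega$ that commute with shifts and satisfy $\eta_{U\ot M}=\id\ot\eta_M$ for all mixed Hodge structures $U$. By Lemma \ref{lem:hodge}(a), $\eta_\bP$ commutes with $\End(\bP)$, so it is given by an element of $A$. It determines $\eta$, because the objects $U\ot\bP\langle\gamma\rangle$ generate. Thus these endomorphisms form the algebra $A$.

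Taking adjoints preserves the conditions on $\eta$, and this defines $\star$. The idempotents are self-adjoint. The operator $N$ is self-adjoint for the Hermitian form in (H), and it changes the sign $(-1)^q$; so $N^\star=-N$. Finally, $Q(w,v)=(-1)^k\overline{Q(v,w)}$ for $v$ of degree $k$, which gives the formula for $a^{\star\star}$.
\end{proof}

\begin{definition}
A graded $A$-module $X$ is \emph{polarized} if it has a sesquilinear form $Q$, pairing $X^{-k}$ with $X^k$, such that $Q(av,w)=Q(v,a^\star w)$ and, for all $k\geq0$:
\begin{itemize}
\item $N^k:X^{-k}\to X^k$ is bijective;
\item $Q(v,N^kv)>0$ for all nonzero $v\in X^{-k}$ with $N^{k+1}v=0$.
\end{itemize}
Vectors $v\in X^{-k}$ with $N^{k+1}v=0$ are called \emph{primitive}.
\end{definition}

\begin{theorem}\label{th:HR}
The modules $\omega(L_\mu\ot L_\nu)$ and $\omega(\bP)$ are polarized.
\end{theorem}

\begin{proof}
Apply (H) to $F(L)\odot F(L')$, where $L$ and $L'$ are the two simple factors. By Lemma \ref{lem:hodge}(b), the primitive parts are sums of objects $U\ot F(L_\lambda\langle\gamma\rangle)$. A form on such an object is a polarization exactly when the induced form on $U$ is one.
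\end{proof}

\subsection{The Yoneda algebra}\label{ss:koszul}
We need the next result as a tool, for every $\bq$. Koszulity was proved for small quantum groups at large orders in \cite{AJS}, and its deduction from purity follows \cite{BGS}. Finite generation was proved for large families in \cite{GK,MPSW,AAPW}.

\begin{proposition}\label{prop:koszul}
The algebra $A$ is Koszul, and $E$ is a finite module over a finitely generated subalgebra of $R^{\mathrm{even}}$.
\end{proposition}

\begin{proof}
The sheaf $F_\gamma(L_\lambda)$ is pure, and locally constant along the orbits of the scaling action. So its stalk at $0$ equals its global cohomology. The stalk has weights bounded above and the global cohomology has weights bounded below. Hence $H^j(F_\gamma(L_\lambda))_0$ is pure of weight $j$ \cite[\S4.5]{S2}.

By \eqref{eq:stalk} with $i=0$, the functor $M\mapsto\C\ot_\cB M$ on Hodge objects takes values in mixed Hodge structures. Its dual is represented by $\bigoplus_\mu\nabla_\mu$, which therefore acquires a Hodge grading. We put its socle in degree $0$. Resolve $L_\lambda$ by sums of objects $U\ot\bP\langle\gamma\rangle$, which are free over $\cB$. The long exact sequences of stalks then show that $\Ext^i(L_\lambda,\nabla_\mu)$ lies in Hodge degree $-i$.

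The duality given by $\star$ fixes the simple objects of $\cO$, so it exchanges $\nabla_\mu$ and $\Delta_\mu$. Hence $\Ext^i(\Delta_\mu,L_\lambda)$ also lies in degree $-i$. By \eqref{eq:ss}, so does $E^i$. Thus $A$ is Koszul.

Since $\nabla_\mu/L_\mu$ lies in negative degrees, $\Ext^i(\bL,\nabla_\mu/L_\mu)$ lies in degrees less than $-i$. So the first of the maps
\begin{equation}\label{eq:onto}
\Ext^\bullet(\bL,L_\mu)\to\Ext^\bullet(\bL,\nabla_\mu),\qquad
\Ext^\bullet(L_\mu,\bL)\to\Ext^\bullet(\Delta_\mu,\bL)
\end{equation}
is onto, and by duality so is the second. In particular $R\to H^\bullet(\cB,\C)^G$ is onto.

Let $n$ be the exponent of $\Gamma$. For a positive root $\beta$, let $x_\beta$ be its root vector, with nilpotency order $N_\beta$. Let $\eta_\beta$ be the degree two generator of the cohomology of $\C[x_\beta]/(x_\beta^{N_\beta})$. We claim that some $\zeta_\beta\in R^{2n}$, of $\Z^\theta$-degree $-nN_\beta\beta$, restricts to $\eta_\beta^n$. If $\beta$ is simple, this subalgebra is a $G$-equivariant retract of $\cB$, and $\eta_\beta^n$ is invariant; so the claim follows from \eqref{eq:onto}. In general, the Lusztig isomorphisms \cite{H2} identify $D$, as an augmented algebra, with the double of a reflected datum in which $x_\beta$ is a simple root vector.

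Order the exponents of the PBW monomials lexicographically. This gives a filtration of $\cB$ whose associated graded algebra is a quantum complete intersection \cite[\S4]{HY}. The cohomology of the latter is finite over the central subalgebra generated by the $\eta_\beta^n$ \cite[\S4]{MPSW}. No positive multiple of $\beta$ is a sum of roots that come after $\beta$ in the convex order. So the smallest exponent of degree $nN_\beta\beta$ is the one involving $\beta$ alone, and $\eta_\beta^n$ is the symbol of $\zeta_\beta$.

The spectral sequence of the filtration now shows that $H^\bullet(\cB,\C)$ is finite over $\C[\zeta_\beta:\beta>0]$. By d\'evissage, so is $\Ext^\bullet(\bL,\nabla_\mu)=\Ext^\bullet_{D^+}(\bL,\C_\mu)$. Exchanging the roles of $\cB$ and $\cB^-$, we get classes $\zeta_{-\beta}$ over which $\Ext^\bullet(\Delta_\mu,\bL)$ is finite.

Lift finite sets of generators of these modules through \eqref{eq:onto}. The $\zeta_{\pm\beta}$ are central in $E$. So by \eqref{eq:ss}, the products of the lifts generate $E$ over $\C[\zeta_{\pm\beta}]$.
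\end{proof}

\subsection{A trace on the basic algebra}\label{ss:trace}

\begin{lemma}\label{lem:trace}
Each block of $A$ has an even top degree $2m$. On it there is a linear form $\sigma$, supported in degree $2m$, such that
\[
\sigma(ab)=(-1)^k\sigma(ba)\qquad(a\in A^k),
\]
and $\sigma(a^\star b)$ polarizes the block, shifted to degrees $-m,\dots,m$. Moreover, there is an element $s=\sum_\mu\pm e_\mu$ that anticommutes with $A^1$.
\end{lemma}

\begin{proof}
Decompose $\omega(\bP)$ into indecomposable graded projectives. Each summand satisfies the Lefschetz condition. So it is a copy $Au$ of some $Ae_\mu$, occupying the degrees $-m_\mu,\dots,m_\mu$. It is polarized by the restriction of $Q$, and every $\mu$ occurs.

The Drinfeld double is unimodular and the square of its antipode is inner. Hence $A$ is a symmetric algebra; let $\tau$ be a symmetrizing form. Suppose that $0\ne a\in e_\nu A^1e_\mu$. Choose a homogeneous $b\in e_\mu Ae_\nu$ such that $ba$ spans the socle of $Ae_\mu$. Then $\tau(ab)=\tau(ba)\ne0$, so $m_\nu\ge m_\mu$. Applying this to $a^\star$ gives equality. Thus $m_\mu=m$ is constant on each block, and we may replace $\tau$ by its component of degree $2m$.

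The top degree of $Ae_\mu$ is one-dimensional. So $Q(au,bu)=k_\mu\tau(a^\star b)$ for a scalar $k_\mu\neq0$. For $a$ as above, $au$ is primitive. Positivity for $a$ and for $a^\star$ gives
\[
k_\mu\,\tau(a^\star aN^{m-1})>0,\qquad -k_\nu\,\tau(aa^\star N^{m-1})>0 .
\]
Hence $k_\nu/k_\mu<0$. After rescaling $\tau$, all the $k_\mu$ in the block are real. Put $s=\sum_\mu\operatorname{sgn}(k_\mu)e_\mu$ and $\sigma(a)=\tau(sa)$. Since $A$ is generated by $A^0$ and $A^1$, these have the stated properties.
\end{proof}

The algebra $E$ is the quadratic dual of $A$, so $s$ also anticommutes with $E^1$. Therefore $R=e_0Ee_0$ is concentrated in even degrees. It is commutative, and it acts on $E$ through the centre.

\section{Harmonic representations}\label{sec:harmonic}

\subsection{Harmonic metrics}
Choose a basis $(a_j)$ of $A^1$ adapted to the idempotents, and let $(\xi_j)$ be the dual basis of $E^1$. For a left $E$-module $Y$ and an $A$-module $X$, put
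\[
X_Y=\textstyle\bigoplus_\mu e_\mu Y\ot e_\mu X,\qquad
\delta=\sum_j\xi_j\ot a_j,\qquad
\Phi_Y(X)=\ker\delta/\operatorname{im}\delta .
\]
Here $\delta$ lies in degree one of the graded algebra
\[
\cA=\textstyle\bigoplus_{\mu,\nu}\Hom_\C(e_\mu Y,e_\nu Y)\ot e_\nu Ae_\mu ,
\]
which acts on $X_Y$. The equation $\delta^2=0$ is equivalent to the quadratic relations of $E$.

For a bounded complex $X$, we define $\Phi_Y(X)$ using the total differential. Short exact sequences give long exact sequences for $\Phi_Y$, so extension classes act on it by connecting maps. This action recovers the $E$-module $Y=\Phi_Y(\bL)$.

Give $Y$ a Hermitian metric for which the $e_\mu Y$ are orthogonal. We extend $\star$ and $\sigma$ to $\cA$ using adjoints and traces on $Y$. Then Lemma \ref{lem:trace} holds for $\cA$, and $X_Y$ is a polarized $\cA$-module whenever $X$ is polarized. We call the metric \emph{harmonic} if
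\[
\Theta:=\delta\delta^\star+\delta^\star\delta=0 .
\]
The following is an analogue of Corlette's theorem \cite{Co}. Its last step is the Bochner argument of Siu and Sampson, in the form used in \cite{Si}.

\begin{lemma}\label{lem:harmonic}
An $E$-module has a harmonic metric if and only if it is semisimple.
\end{lemma}

\begin{proof}
We may work in one block, with $m\ge1$. The form $\langle a,b\rangle=\sigma(a^\star bN^{m-1})$ is positive definite on $\cA^1$. If $u\in\cA^0$ is self-adjoint, then so is the operator $[u,-]$ on $\cA^1$, and
\begin{equation}\label{eq:moment}
\langle\delta,[u,\delta]\rangle=-\sigma(u\,\Theta N^{m-1}).
\end{equation}

Suppose that $\Theta=0$, and let $u$ be the orthogonal projection onto a submodule. Then $(1-u)\delta u=0$, so the left side of \eqref{eq:moment} is $\|u\delta(1-u)\|^2$. This vanishes, and the orthogonal complement is a submodule.

Conversely, suppose that $Y$ is semisimple. Then the orbit of $\delta$ under the units of $\cA^0$ is closed \cite{Ki}. After a change of metric, $\delta$ has minimal norm in its orbit. So \eqref{eq:moment} vanishes for every self-adjoint $u$, and $N^{m-1}\Theta=0$. If $m=1$ we are done. Otherwise, $\Theta$ is primitive. Since $\delta^2=(\delta^\star)^2=0$, we have
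\[
\Theta^\star=-\Theta,\qquad \Theta^2=\delta z+z\delta,\quad\text{where } z=\delta^\star\delta\delta^\star .
\]
Therefore $\sigma(\Theta^\star\Theta N^{m-2})=0$. Positivity on primitive elements gives $\Theta=0$.
\end{proof}

\begin{lemma}\label{lem:kahler}
Let $X$ be polarized, and let $Y$ have a harmonic metric. Denote by $d$ and $d'$ the actions of $\delta$ and $\delta^\star$ on $X_Y$. There is a decomposition $X_Y=\cH\oplus\cH'$ of graded $\C[N]$-modules such that $d$ and $d'$ vanish on $\cH$, their images lie in $\cH'$, and $\cH$ represents the cohomology of each of $d$, $d'$ and $d+d'$. In particular, $\cH$ inherits the Lefschetz and positivity conditions.
\end{lemma}

\begin{proof}
Complete $N$ and the degree operator to an $\mathfrak{sl}_2$-triple, with lowering operator $\Lambda$. Let $\mathsf w$ be the Weyl element. On a primitive vector $v$ of degree $-k$, it is given by
\[
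\mathsf w\,\frac{N^jv}{j!}=(-1)^j\frac{N^{k-j}v}{(k-j)!}.
\]
Since $N^\star=-N$, the form $Q(v,\mathsf w v')$ is positive definite. Denote adjoints for it by ${}^*$.

An element of $\cA^1$ commutes with $N$ and has degree one, so it is a highest vector of weight one in $\End(X_Y)$. Hence $a^*=\mathsf w^{-1}a^\star\mathsf w=[\Lambda,a^\star]$ for $a\in\cA^1$. This gives the K\"ahler identities
\[
d^*=[\Lambda,d'],\qquad d'^*=-[\Lambda,d].
\]
Write $\{\,,\}$ for anticommutators, and put $\Box=\{d,d^*\}$. Then
\begin{gather*}
\Box-\{d',d'^*\}=[\Lambda,\{d,d'\}]=0,\qquad \{d,d'^*\}=-[\Lambda,d^2]=0,\\
[N,\Box]=\{d,d'\}=0 .
\end{gather*}
So $d$, $d'$ and $d+d'$ have Laplacians $\Box$, $\Box$ and $2\Box$. Take $\cH=\ker\Box$ and $\cH'=\operatorname{im}\Box$.
\end{proof}

\subsection{The K\"unneth formula}
By Proposition \ref{prop:koszul}, the simple $E$-modules are finite-dimensional. For each closed point $x\in\Spec R$, the set $\cY_x$ of those on which $R$ acts through $x$ is finite.

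\begin{theorem}\label{th:kunneth}
Let $Y\in\cY_x$. There are integers $n^Y_{Y'Y''}\ge0$ and isomorphisms
\[
\Phi_Y(M\ot M')\simeq\bigoplus_{Y',Y''\in\cY_x}\big(\Phi_{Y'}(M)\ot\Phi_{Y''}(M')\big)^{\oplus n^Y_{Y'Y''}},
\]
natural in the bounded complexes of $D$-modules $M$ and $M'$.
\end{theorem}

\begin{proof}
Give $Y$ a harmonic metric, and put $B=A\ot A$. By \eqref{eq:T}, the left side is the cohomology of $T_Y\ot_B(M\boxtimes M')$. Here $T_Y$ is a graded projective right $B$-module with a differential $d$ of degree one. We shall determine $T_Y$ up to homotopy.

\smallskip
\emph{Step 1. The complex $T_Y$ is linear up to homotopy.}
Its reduction modulo the radical of $B$ is $(\bL\ot\bL)_Y$. By Theorem \ref{th:HR}, Lemma \ref{lem:kahler} applies to this space; let $\cH$ be its harmonic part. After removing contractible summands, $T_Y$ becomes $\cH\ot_{B^0}B$. The differential now has components $\cH^k\to\cH^{k+1-j}\ot B^j$, with $j\ge1$. Let $\epsilon$ be the component with $j=1$.

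The homotopy category of such complexes has a bounded $t$-structure, obtained by truncating according to the degrees of the generators. Indeed, in a minimal complex the generators of degree $\le k$ span a subcomplex. Also, there are no nonzero maps of degree zero from a module generated in degrees $\le0$ to one generated in degrees $\ge1$. The cohomology objects of $T_Y$ are the complexes $(\cH^k\ot_{B^0}B,\epsilon)$.

The action of $N$ on $T$ gives a morphism $T_Y\to T_Y[2]$. By Lemma \ref{lem:kahler}, its $k$-th power induces an isomorphism between the cohomology objects in degrees $-k$ and $k$. Deligne's criterion \cite{D2} says that an object with such an endomorphism is the sum of its shifted cohomology objects. Hence
\begin{equation}\label{eq:linear}
T_Y\simeq(\cH\ot_{B^0}B,\ \epsilon).
\end{equation}

\smallskip
\emph{Step 2. The linear complex is semisimple.}
Write $\epsilon=\epsilon_1+\epsilon_2$, according to the two factors of $B$. Each summand has square zero, so it defines an $E$-module structure on $\cH$. We show that the first is semisimple; the proof for the second is the same.

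We have $\epsilon_1=\sum_j\partial_j\ot a_j$, where $\partial_j$ is the connecting map of $\xi_j$ for the functor $M\mapsto(M\ot\bL)_Y$ with differential $d$. It has degree zero and commutes with $N$. Define $\partial_j'$ and $\epsilon_1'$ in the same way, using $d'$. By Lemma \ref{lem:kahler}, the connecting maps for $d+d'$ are $\partial_j+\partial'_j$. Thus $\epsilon_1$, $\epsilon_1'$ and $\epsilon_1+\epsilon_1'$ all have square zero, and
\begin{equation}\label{eq:anti}
\epsilon_1\epsilon_1'+\epsilon_1'\epsilon_1=0 .
\end{equation}

Let $M$ be a Hodge object with $\omega(M)$ in degrees $i$ and $i+1$. By Lemma \ref{lem:hodge}(c), there is a natural pairing $Q$ between $(M^\vee\ot\bL)_Y$ and $(M\ot\bL)_Y$. On the pure layers of $M$, it is the product of the pairing on $(\bL\ot\bL)_Y$ and the pairing on $\omega(M^\vee)\times\omega(M)$.

Take $v',v\in\cH$, $u'\in\omega(M^\vee)^{-i-1}$ and $u\in\omega(M)^i$. Lift $v'\ot u'$ to $w'\in(M^\vee\ot\bL)_Y$, and lift $v\ot u$ to $w\in(M\ot\bL)_Y$. Harmonic vectors are $Q$-orthogonal to the images of $d$ and $d'$. So the identity $Q(dw',w)=Q(w',d'w)$ reads
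\[
\sum_jQ(\partial_jv',v)\,Q(u',a_j^\star u)=\sum_jQ(v',\partial_j'v)\,Q(u',a_ju).
\]
The space $A^1$ acts faithfully on the sum of the subquotients $W_k\bP/W_{k-2}\bP$. Consequently
\[
\textstyle\epsilon_1'=\sum_j\partial_j^\sharp\ot a_j^\star ,
\]
where $\sharp$ denotes the adjoint for $Q$.

The $\partial_j$ and $\partial_j'$ preserve the primitive part of $\cH^{-k}$. On it, the form $Q(\,\cdot\,,N^k\,\cdot\,)$ is a Hermitian metric, and the last formula says that $\epsilon_1'=\epsilon_1^\star$. By \eqref{eq:anti}, this metric is harmonic. Lemma \ref{lem:harmonic} shows that the primitive part is semisimple. By the Lefschetz decomposition, so is $\cH$.

\smallskip
\emph{Step 3. Conclusion.}
Since $\epsilon^2=0$, the degree one generators of the two $E$-actions anticommute. Multiply those of the second action by the element $s$ of the first. We obtain two commuting semisimple actions. So $\cH$ is a sum of modules $Y'\ot Y''$, with $Y'$ and $Y''$ simple. On each summand, $\epsilon=\delta\ot1+s\ot\delta$. By \eqref{eq:linear}, the formula follows from the K\"unneth theorem for vector spaces.

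It remains to see that $Y',Y''\in\cY_x$. A homogeneous $\zeta\in R$ acts naturally on $\Phi_Y(X)$ through $\zeta\ot\id_X$. It acts as the scalar $\zeta(x)$ when $X$ is simple. By d\'evissage, $\zeta(x)$ is its only eigenvalue for every $X$. On $\cH=\Phi_Y(\bL\ot\bL)$, both actions of $\zeta$ agree with this one, because the category is braided.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:K}}\label{sec:proof}

\subsection{Detecting supports}
Put $\Phi_x=\bigoplus_{Y\in\cY_x}\Phi_Y$. For a bounded complex $M$, consider $M_E$, where $E$ is the left regular module. It is a differential right $E$-module, with a finite filtration whose layers are projective with zero differential. Since $A$ is Koszul, its cohomology is $\Ext^\bullet(\bL,M)$. Moreover, $M_Y=M_E\ot_EY$.

Fix algebra generators $r_1,\dots,r_l$ of $R$. Let $\mathrm{Kos}_x$ be the Koszul complex on the elements $r_i-r_i(x)$. The homology of $E\ot_R\mathrm{Kos}_x$ has finite length, with composition factors in $\cY_x$. So for any differential right $E$-module $W$ that is flat over $E$,
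\begin{equation}\label{eq:kos}
W\ot_EY\text{ acyclic for all }Y\in\cY_x\quad\Longrightarrow\quad W\ot_R\mathrm{Kos}_x\text{ acyclic.}
\end{equation}

\begin{lemma}\label{lem:detect}
\begin{enumerate}
\item[(a)] $x\in\supp M$ if and only if $\Phi_x(M)\ne0$.
\item[(b)] Let $W$ be as in \eqref{eq:kos}, of countable dimension. If $W\ot_EY$ is acyclic for every simple $Y$, then $W$ is acyclic.
\item[(c)] $\Phi_x(\C)$ is one-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x\notin\supp M$, then the localization of $M_E$ at $x$ is acyclic. Because of its filtration it is contractible, and so $\Phi_x(M)=0$. The converse follows from \eqref{eq:kos} and Nakayama's lemma.

(b) Every operator on a nonzero complex vector space of countable dimension has nonempty spectrum. So if $H(W)\ne0$, then the cone of $r_1-c_1$ on $W$ is not acyclic for some $c_1\in\C$. Repeating this with $r_2,\dots,r_l$, we find a point $x$ that contradicts \eqref{eq:kos}.

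(c) We have $\Phi_Y(\C)=e_0Y$. The simple $E$-modules with $e_0Y\neq0$ correspond to the simple modules over the commutative algebra $e_0Ee_0=R$.
\end{proof}

\subsection{The double}
We prove Theorem \ref{th:main}, for bounded complexes $M$ and $M'$. Let $\ev:M'^*\ot M'\to\C$ be the evaluation, and let $\C\to J$ be the inclusion into its cone.

Suppose that $x\in\supp M'$. The map $\id_{M'}\ot\ev$ is a split epimorphism and $\Phi_x(M')\ne0$. So Theorem \ref{th:kunneth} shows that $\Phi_x(\ev)\ne0$. By Lemma \ref{lem:detect}(c), $\Phi_x(\ev)$ is onto. Applying Theorem \ref{th:kunneth} again, we find that $\Phi_x(\id_X\ot\ev)$ is onto for every $X$. Equivalently,
\begin{equation}\label{eq:ghost}
\Phi_x(X)\to\Phi_x(X\ot J)\quad\text{is zero for every }X .
\end{equation}

If also $x\in\supp M$, it follows that $\Phi_x(M\ot M'^*\ot M')\neq0$. By the braiding, this complex lies in $\langle M\ot M'\rangle$. Hence $x\in\supp(M\ot M')$. The opposite inclusion is in \S\ref{ss:supp}, and the tensor product property is proved.

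Now assume that $\supp M\subseteq\supp M'$, and let
\[
W=\varinjlim_n\,(M\ot J^{\ot n})_E .
\]
Then $W\ot_EY$ is acyclic for every $Y\in\cY_x$. For $x\in\supp M'$ this follows from \eqref{eq:ghost}. For the other points it follows from Lemma \ref{lem:detect}(a), since $x\notin\supp M$. So $W$ is acyclic, by Lemma \ref{lem:detect}(b).

This means that $\varinjlim_n\Ext^\bullet(X,M\ot J^{\ot n})=0$ for $X=\bL$, and hence for every bounded complex $X$. Taking $X=M$, we see that $M\to M\ot J^{\ot n}$ vanishes in the derived category for some $n$. So $M$ is a summand of the fibre of this map, which belongs to $\langle M'\rangle$. This proves \eqref{eq:build}, and with it Theorem \ref{th:main}. \qed

\subsection{The Hopf algebra $K$}
We prove Theorem \ref{th:K}. Identify $D$-modules with Yetter--Drinfeld modules over $K$. The forgetful functor has the exact right adjoint $I(M)=K\ot M$, with the cofree coaction and the action
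\[
h\cdot(k\ot v)=h_{(1)}k\,\mathcal S(h_{(3)})\ot h_{(2)}v .
\]
Filter $K$ by sub-bimodules with simple layers. Then, as a $K$-module, $I(M)$ has a filtration with layers $S_1\ot M\ot S_2$, where $S_1$ and $S_2$ are simple. Hence $I(M)\in\langle M\rangle$. There are $R$-linear isomorphisms
\begin{equation}\label{eq:adj}
\Ext^\bullet_K(X,M)\simeq\Ext^\bullet_D(\C,I(M\ot X^*)).
\end{equation}
In particular these modules are finite over $R$, and \S\ref{ss:supp} applies.

Suppose that $\supp M\subseteq\supp M'$, and put $X=I(M'\ot S^*)$. By \eqref{eq:adj}, the support of $X$ as a complex of $D$-modules contains $\supp M'$. Let $\zeta$ be a finite set of homogeneous generators of the annihilator of $\Ext_K^\bullet(M,M)$ in $R$. By \eqref{eq:build} for $D$, the object $\kappa(\zeta)$ lies in the thick ideal generated by $X$. Restricting to $K$, we obtain
\[
M\in\langle\kappa(\zeta)\rangle\subseteq\langle X\rangle\subseteq\langle M'\rangle .
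\]
This proves \eqref{eq:build} for $K$, and so the classification.

For arbitrary $M$ and $M'$, choose $\zeta$ with $V(\zeta)=\supp M\cap\supp M'$. By \eqref{eq:build}, $\kappa(\zeta)$ belongs to both $\langle M\rangle$ and $\langle M'\rangle$. Since $S$ generates the bounded derived category,
\[
\kappa(\zeta)\ot\kappa(\zeta)\in\langle M\ot S\ot M'\rangle .
\]
The support of the left side is $V(\zeta)$. This gives one inclusion in the formula of the theorem, and the other is in \S\ref{ss:supp}.

Finally, suppose that $K$ is quasitriangular. The braiding gives a section of the forgetful functor, so $R\to H^\bullet(K,\C)$ is onto. It also gives $\langle M\ot S\ot M'\rangle=\langle M\ot M'\rangle$, because $\C$ is a summand of $S$. \qed

\end{document}
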